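# Boundary observability of waves in periodic media up to the optimal frequency

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove two-sided boundary observability estimates, uniform in the period $\varepsilon$, for waves in periodic media whose data are spanned by eigenfunctions with eigenvalues up to a small multiple of $\varepsilon^{-2}$. This is the optimal order, conjectured by Lin and Shen. The best previous range in dimension $d\ge2$ was $\varepsilon^{-4/3}$. The result holds for systems, including elasticity, with Hölder coefficients in $C^{1,\alpha}$ domains. For scalar equations it holds on every part of the boundary that satisfies the geometric control condition for the homogenised medium.

## 1. Introduction

A composite of period $\varepsilon$ is expected to act like its homogenised medium on all waves of frequency $\omega\ll1/\varepsilon$. Operator-norm estimates do not reach that far. For a one-dimensional viscoelastic model that contains the wave equation, Cherednichenko and Waurick [7] bound the resolvent error by $C\varepsilon(1+\omega^2)$, which is small only for $\omega\ll\varepsilon^{-1/2}$. For undamped waves a loss of this kind is unavoidable, because dispersion shifts phases [8].

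One can still ask whether *energy* travels and reflects as in the homogenised medium throughout the range $\omega\ll1/\varepsilon$. The standard test is the problem of uniform boundary observability, which goes back to Lions [19]. We solve it in this whole range.

### Setting

Let $\Omega\subset\mathbb R^d$, $d\ge2$, be a bounded connected $C^{1,\alpha}$ domain, $0<\alpha\le1$, with outer normal $n$. Let $A_{ij}(y)$, $1\le i,j\le d$, be real $m\times m$ matrices, Hölder continuous and periodic with respect to a lattice $\Lambda$. Assume
$$A_{ij}^T=A_{ji},\qquad A_{ij}v_j\cdot v_i\ge c\sum_i|v_i|^2\quad(v_i\in\mathbb R^m).$$
Let $\rho$ be a measurable $\Lambda$-periodic function of mean $1$, bounded above and below by positive constants. Write $A^\varepsilon=A(\cdot/\varepsilon)$, $\rho^\varepsilon=\rho(\cdot/\varepsilon)$ and
$$\mathcal L_\varepsilon=-\partial_iA^\varepsilon_{ij}\partial_j,\qquad \partial_\nu=n_iA^\varepsilon_{ij}\partial_j,\qquad \mathcal D_\varepsilon=\{u\in H^1_0(\Omega;\mathbb C^m):\mathcal L_\varepsilon u\in L^2(\Omega)\}.$$

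Linear elasticity is included. Adding a small positive constant multiple of the null Lagrangian $(\operatorname{div}u)^2-\partial_iu_j\partial_ju_i$ to the elastic energy gives the positivity above. It changes neither $\mathcal L_\varepsilon u$ nor the traction $\partial_\nu u$ for $u\in\mathcal D_\varepsilon$.

Let $\hat A$ be the homogenised tensor, $\mathcal L_0=-\partial_i\hat A_{ij}\partial_j$, and $\mathbf a(\xi)=\hat A_{ij}\xi_i\xi_j$. Let $c_*>0$ be the largest constant with $\mathbf a(\xi)\ge c_*^2|\xi|^2$ for real $\xi$.

Let $\mathcal L_\varepsilon\Phi_j=\omega_j^2\rho^\varepsilon\Phi_j$, $0<\omega_1\le\omega_2\le\cdots$, be the Dirichlet eigenpairs, with $\Phi_j$ real and orthonormal in $L^2(\Omega,\rho^\varepsilon dx)$. Put $\omega_{-j}=-\omega_j$ and $\Phi_{-j}=\Phi_j$. The solutions of
$$\rho^\varepsilon\partial_t^2u+\mathcal L_\varepsilon u=0\ \text{ in }\mathbb R\times\Omega,\qquad u|_{\partial\Omega}=0$$
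and their energies are
$$u=\sum_{j\ne0}c_je^{-i\omega_jt}\frac{\Phi_j}{|\omega_j|},\qquad E(u)=\frac12\int_\Omega\big(\rho^\varepsilon|\partial_tu|^2+A^\varepsilon\nabla u\cdot\nabla\bar u\big)=\sum|c_j|^2. \tag{1.1}$$
We call $u$ **$\delta$-filtered** if $c_j=0$ whenever $|\omega_j|>\delta/\varepsilon$.

### Previous results

The problem is to find the eigenvalues $\lambda=\omega_j^2$ that may be allowed in (1.1) so that $\int_0^T\!\int_{\partial\Omega}|\partial_\nu u|^2\asymp E(u)$ uniformly in $\varepsilon$. Some cutoff is necessary [1]. The scale $\lambda\lesssim\varepsilon^{-2}$ was reached in one dimension by Castro and Zuazua [5, 6], and by Lebeau [17] for interior observation with an oscillating density. For boundary observation with $d\ge2$, the known ranges are as follows.

| Authors | Eigenvalue range |
|---|---|
| Lin and Shen [18], with its erratum | $\lambda\lesssim\varepsilon^{-1/2}$ |
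| Geng, Wang and Wang [9] (October 2026) | $\lambda\lesssim\varepsilon^{-1}$ |
| Huang and Zhuge [14] (November 2026) | $\lambda\lesssim\varepsilon^{-4/3}$ |

The last two results concern scalar equations with Lipschitz coefficients, in $C^3$ and $C^{2,1}$ domains respectively, observed on the whole boundary for a large time. The paper [14] records the scale $\varepsilon^{-2}$, conjectured in [18], as open, and [9] announces further work on it. It was open even for a single eigenfunction: Kenig, Lin and Shen [15] reached $\varepsilon^{-1}$, and [14] reached $\varepsilon^{-4/3}$.

### New results

**Theorem 1 (uniform Rellich estimate).** There are $\delta_0,C>0$ such that, for all $\varepsilon>0$, $0\le\omega\le\delta_0/\varepsilon$ and $u\in\mathcal D_\varepsilon$,
$$\|\partial_\nu u\|_{L^2(\partial\Omega)}\le C\big(\omega\|u\|_{L^2(\Omega)}+\|(\mathcal L_\varepsilon-\omega^2\rho^\varepsilon)u\|_{L^2(\Omega)}\big).$$

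For $m=1$, a **ray** of duration $T_0$ is a Lipschitz curve $X:[0,T_0]\to\overline\Omega$ such that
$$\hat A^{-1}\dot X\cdot\dot X=1\ \text{ a.e.},\qquad \ddot X=-\hat An(X)\,\lambda_X\ \text{ in }\mathcal D'(0,T_0),$$
where $\lambda_X\ge0$ is a Radon measure carried by $\{t:X(t)\in\partial\Omega\}$. These are the elastic billiard trajectories of the homogenised medium (compare [20]). They include specular reflection and gliding along the boundary.

Let $\Gamma\subset\partial\Omega$ be nonempty and relatively open. We consider two conditions on $(\Gamma,T_0)$.

* **(M)** For some $x_0$, $\Gamma\supset\{x:(x-x_0)\cdot n(x)>0\}$ and $T_0=2c_*^{-1}\max_{\overline\Omega}|x-x_0|$.
* **(G)** We have $m=1$, and $\lambda_X(\{t:X(t)\in\Gamma\})>0$ for every ray of duration $T_0$.

The choice $\Gamma=\partial\Omega$ is always allowed in (M). Condition (G) is the geometric control condition of Bardos, Lebeau and Rauch [3], in a form that makes sense for a $C^1$ boundary.

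**Theorem 2 (observability).** Assume (M) or (G), and let $T_*>T_0$. There are $\delta,C>0$ such that, for all $\varepsilon>0$, all $T\ge T_*$ and every $\delta$-filtered wave $u$,
$$C^{-1}TE(u)\le\int_0^T\!\!\int_\Gamma|\partial_\nu u|^2\le\int_0^T\!\!\int_{\partial\Omega}|\partial_\nu u|^2\le CTE(u).$$

Since $|\partial_\nu u|\asymp|\nabla u|$ on $\partial\Omega$, the case $\Gamma=\partial\Omega$ proves the conjecture of Lin and Shen.

**Corollary 3.** Take $\Gamma,\delta,T$ as in Theorem 2.

1. If $0<\omega_j\le\delta/\varepsilon$, then $\|\partial_\nu\Phi_j\|_{L^2(\Gamma)}\asymp\|\partial_\nu\Phi_j\|_{L^2(\partial\Omega)}\asymp\omega_j$.
2. For initial data $(y,\rho^\varepsilon\partial_ty)(0)=(y_0,y_1)\in L^2\times H^{-1}$, there is a Dirichlet control $v\in L^2((0,T)\times\Gamma)$ that brings all modes with $\omega_j\le\delta/\varepsilon$ to rest at time $T$. It satisfies $\|v\|\le CT^{-1/2}(\|y_0\|_{L^2}+\|y_1\|_{H^{-1}})$, uniformly in $\varepsilon$.

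**Theorem 4 (optimality).** In every dimension there are a smooth scalar medium and a number $M$ with the following property. For every $\Omega$ and $T$ there are $M$-filtered waves $u_\varepsilon$ with $E(u_\varepsilon)=1$ and $\int_0^T\!\int_{\partial\Omega}|\partial_\nu u_\varepsilon|^2=O(\varepsilon)$ as $\varepsilon\to0$.

The constants $\delta_0$ and $\delta$ come from compactness arguments and are not explicit. We treat only the undamped equation.

### Method and credit

We never compare $u$ with a solution of the homogenised problem. The proof rests on two other devices.

First, we take the Schur complement on Gelfand fibres used in [7] to *complex* quasimomenta. Combined with the averaging over circles from the Malgrange–Ehrenpreis theorem [13, §7.3], it bounds the energy within a few wavelengths of $\partial\Omega$ by the traction.

Second, we replace the derivative in Rellich's multiplier by a lattice translation of about one wavelength, which commutes exactly with the operator. Kenig and Shen [16] used translations by one period in static Rellich estimates.

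Together these give Theorem 1 and a boundary transport equation of the type found by Gérard and Leichtnam [10]. Such equations are used for observability with fixed coefficients in [4]. We extract rays from ours by a theorem of Smirnov [22].

## 2. Preliminaries

The dot product is bilinear, and $v^*$ is the conjugate transpose. **Functions on $\Omega$ are extended by zero.** We write $\|\cdot\|_S$ for the $L^2(S)$ norm and omit $S=\mathbb R^d$. Put $d_\Omega=\operatorname{dist}(\cdot,\partial\Omega)$ and $\Omega_r=\{x\in\Omega:d_\Omega(x)<r\}$. For $r\le r_0(\Omega)$, Fubini's theorem and the trace inequality give
$$cr^{d-1}\|w\|^2_{\Omega_{r/2}}\le\int_{\partial\Omega}\|w\|^2_{\Omega\cap B(x,r)}\,dS(x)\le Cr^{d-1}\|w\|^2_{\Omega_r}, \tag{2.1}$$
$$\|w\|^2_{\partial\Omega}\le C\big(r^{-1}\|w\|^2_{\Omega_r}+r\|\nabla w\|^2_{\Omega_r}\big). \tag{2.2}$$
Set $\|v\|_{1,h}^2=\|\nabla v\|^2+h^{-2}\|v\|^2$ on $H^1(\mathbb R^d)$, and let $\|\cdot\|_{-1,h}$ be the dual norm. By (2.2),
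$$\|g\,dS\|_{-1,h}\le Ch^{1/2}\|g\|_{\partial\Omega}\qquad(h\le r_0). \tag{2.3}$$

We use the boundary Lipschitz estimate of Avellaneda and Lin ([2]; [21, Chapter 5]) in the following form. Let $x\in\partial\Omega$ and $r\le r_0$. If $\mathcal L_\varepsilon w=0$ in $\Omega\cap B(x,r)$ and $w=0$ on $\partial\Omega\cap B(x,r)$, then, uniformly in $\varepsilon>0$,
$$s^{-d/2}\|\nabla w\|_{\Omega\cap B(x,s)}\le Cr^{-d/2}\|\nabla w\|_{\Omega\cap B(x,r)}\qquad(0<s\le r). \tag{2.4}$$

**Lemma 2.1.** Let $u\in\mathcal D_\varepsilon$ and $F=(\mathcal L_\varepsilon u)|_\Omega$. Then $g=\partial_\nu u$ exists in $L^2(\partial\Omega)$, in the sense that
$$\mathcal L_\varepsilon u=F+g\,dS\quad\text{in }H^{-1}(\mathbb R^d). \tag{2.5}$$
For all $h\le r_0$,
$$\|g\|^2_{\partial\Omega}\le C\big(h^{-1}\|\nabla u\|_{\Omega_h}^2+h\|F\|^2_{\Omega_h}\big). \tag{2.6}$$
In particular $\|g\|_{\partial\Omega}\le C\|F\|$.

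*Proof.* Fix $x\in\partial\Omega$, and put $s_j=2^{-j}h$ and $O_j=\Omega\cap B(x,s_j)$. Let $w_j\in H^1_0(O_j)$ solve $\mathcal L_\varepsilon w_j=F$ in $O_j$, so that $\|\nabla w_j\|\le Cs_j\|F\|_{O_j}$. Write
$$u=(u-w_0)+\sum_{j<J}(w_j-w_{j+1})+w_J$$
and apply (2.4) to all terms but the last. This gives
$$s_J^{-d/2}\|\nabla u\|_{O_J}\le Ch^{-d/2}\|\nabla u\|_{O_0}+C\sum_{j\le J}s_j^{1-d/2}\|F\|_{O_j}.$$
Take $L^2(dS(x))$ norms and use (2.1) and $\sum s_j^{1/2}\le Ch^{1/2}$. For $r=s_J/2$ we obtain
$$r^{-1/2}\|\nabla u\|_{\Omega_r}\le CZ,\qquad Z:=h^{-1/2}\|\nabla u\|_{\Omega_h}+h^{1/2}\|F\|_{\Omega_h}.$$

The functional $\ell(v)=\int_\Omega(A^\varepsilon\nabla u\cdot\nabla v-F\cdot v)$ vanishes on $H^1_0(\Omega)$. Hence $\ell(v)=\ell\big(v(1-d_\Omega/r)_+\big)$ for smooth $v$. Letting $J\to\infty$ gives $|\ell(v)|\le CZ\|v\|_{\partial\Omega}$, which proves (2.5) and (2.6). The last claim follows from the case $h=r_0$ and the energy estimate. ∎

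**Lemma 2.2.** In the same notation, for $\Psi\in H^1(\mathbb R^d;\mathbb C^{m\times d})$ and $w\in W^{1,1}(\mathbb R^d)$,
$$\Big|\int(A^\varepsilon-\hat A)\nabla u\cdot\Psi\Big|\le C\varepsilon\Big(\int\big(|\nabla u||\nabla\Psi|+|F||\Psi|\big)+\int_{\partial\Omega}|g||\Psi|\Big),$$
$$\Big|\int(\rho^\varepsilon-1)w\Big|\le C\varepsilon\int|\nabla w|.$$

*Proof.* The correctors $\chi_j$ are the periodic mean-zero solutions of $\partial_i(A_{ij}+A_{ik}\partial_k\chi_j)=0$. They are Lipschitz by Schauder theory, and $\hat A_{ij}$ is the mean of the bracket. There are bounded periodic $\Theta_{kij}=-\Theta_{ikj}$ with
$$A_{ij}+A_{ik}\partial_k\chi_j-\hat A_{ij}=\partial_k\Theta_{kij};$$
see [15, Lemma 2.1]. By the symmetry of $A$ and $\hat A$ and the skew-symmetry of $\Theta$, the first integral equals
$$\varepsilon\int\big(A^\varepsilon_{ik}\chi_j^\varepsilon-\Theta^\varepsilon_{kij}\big)\partial_k\Psi_j\cdot\partial_iu-\varepsilon\int A^\varepsilon\nabla u\cdot\nabla(\chi_j^\varepsilon\Psi_j).$$
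Apply (2.5) to the last term. For the second inequality, write $\rho-1$ as the divergence of a bounded periodic field. ∎

From now on $h$ is the inverse frequency, and
$$P=\mathcal L_\varepsilon-h^{-2}\rho^\varepsilon,\qquad f=(Pu)|_\Omega,\qquad e(u)=|\nabla u|+|u|/h.$$
For $v\in H^2(\mathbb R^d)$ put $[v]=|v|+h|\nabla v|+h^2|\nabla^2v|$. If $\varepsilon\le h$, then (2.5) and Lemma 2.2, with $\Psi=\nabla v$ and $w=u\cdot v$, give
$$\Big|\langle(\mathcal L_0-h^{-2})u,v\rangle-\int_{\partial\Omega}g\cdot v\Big|\le C\int\Big(|f|+\frac{\varepsilon}{h^2}e(u)\Big)[v]+C\varepsilon\int_{\partial\Omega}|g||\nabla v|. \tag{2.7}$$

## 3. The traction controls the energy near the boundary

**Lemma 3.1.** Let $0<\beta\le1$ and $0<\theta\le1/2$. There are $c,C>0$ such that, for $\varepsilon\le ch$, every unit vector $n$ and every compactly supported $v\in H^1(\mathbb R^d)$,
$$\|e^{\beta n\cdot x/h}v\|_{1,h}\le C\max_{|s-1|\le\theta}\|e^{s\beta n\cdot x/h}Pv\|_{-1,h}.$$

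*Proof.* By scaling we may take $\varepsilon=1$. Then $\gamma=1/h$ is small. The Gelfand transform
$$V(\zeta)(y)=\sum_{k\in\Lambda}v(y+k)e^{-i\zeta\cdot(y+k)}$$
is an entire function of $\zeta\in\mathbb C^d$ with values in $H^1(\mathbb R^d/\Lambda)$. The transform of $Pv$ is $H(\zeta)=P(\zeta)V(\zeta)$, where
$$P(\zeta)=-(\partial_j+i\zeta_j)A_{jk}(\partial_k+i\zeta_k)-\gamma^2\rho.$$

Let $V_l$, $l\in\Lambda^*$, denote Fourier coefficients, and put
$$\|V\|^2_{\pm,\xi}=\sum_l(|l+\xi|^2+\gamma^2)^{\pm1}|V_l|^2.$$
Let $Q=\{\xi:|\xi|\le|\xi+l|\text{ for all }l\in\Lambda^*\}$ be the Brillouin zone. For real vectors $a,b$, Plancherel's theorem gives
$$\int_{Q+a}\|V(\xi+ib)\|^2_{+,\xi}\,d\xi=c_\Lambda\|e^{b\cdot x}v\|^2_{1,h},\qquad\int_{Q+a}\|H(\xi+ib)\|^2_{-,\xi}\,d\xi=c_\Lambda\|e^{b\cdot x}Pv\|^2_{-1,h}. \tag{3.1}$$
Fix $\xi\in Q$ and put $\zeta_0=\xi+i\beta\gamma n$.

*Large quasimomenta.* We have
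$$\operatorname{Re}\langle P(\zeta_0)V,\bar V\rangle\ge c\|(\nabla+i\xi)V\|_{L^2}^2-C\gamma^2\|V\|_{L^2}^2.$$
Since $|l+\xi|\ge|\xi|$, there is a constant $K$ such that
$$\|V(\zeta_0)\|_{+,\xi}\le C\|H(\zeta_0)\|_{-,\xi}\qquad\text{if }|\xi|\ge K\gamma. \tag{3.2}$$

*Small quasimomenta.* Let $|\zeta|\le(K+2)\gamma$, and split $V=V_0+V^\perp$ into its constant and mean-zero parts. Then
$$\|V\|_{\pm,\operatorname{Re}\zeta}\asymp\gamma^{\pm1}|V_0|+\|V^\perp\|_{H^{\pm1}}.$$
The mean-zero block of $P(\zeta):H^1\to H^{-1}$ is $\mathcal L_1+O(\gamma)$, so it is uniformly invertible. Writing $\langle\cdot\rangle$ for the cell average, the other blocks are
$$P^{00}=\langle A_{jk}\rangle\zeta_j\zeta_k-\gamma^2,\qquad P^{\perp0}=-i\zeta_k\,\partial_jA_{jk}+O(\gamma^2),\qquad P^{0\perp}=-i\zeta_j\langle A_{jk}\partial_k\,\cdot\,\rangle+O(\gamma^2).$$
As $\mathcal L_1\chi_k=\partial_jA_{jk}$, the Schur complement is $\gamma^2(\mathbf a(\zeta/\gamma)-I)+O(\gamma^3)$. Block inversion now shows that, for any fixed $C_1$ and small enough $\gamma$,
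$$|(\mathbf a(\zeta/\gamma)-I)^{-1}|\le C_1\quad\Longrightarrow\quad\|V(\zeta)\|_{+,\operatorname{Re}\zeta}\le C\|H(\zeta)\|_{-,\operatorname{Re}\zeta}. \tag{3.3}$$

Let $|\xi|<K\gamma$. The polynomial $z\mapsto\det(\mathbf a(\zeta_0/\gamma+zn)-I)$ has degree $2m$ and leading coefficient $\det\mathbf a(n)\ge c_*^{2m}$. Consider the circles
$$|z|=r_j:=\frac{j\beta\theta}{2m+1},\qquad1\le j\le2m+1.$$
At least one of them has distance at least $r_1/2$ from every root. On that circle Cramer's rule gives the hypothesis of (3.3) for $\zeta=\zeta_0+\gamma zn$, with $C_1$ independent of $\xi$, $n$ and $\gamma$. Moreover, $V(\zeta_0)$ is the mean of $V(\zeta)$ over the circle. Therefore
$$\|V(\zeta_0)\|^2_{+,\xi}\le C\sum_j\int_{|z|=r_j}\|H(\zeta_0+\gamma zn)\|^2_{-,\,\xi+\gamma(\operatorname{Re}z)n}\,|dz|. \tag{3.4}$$

Integrate (3.2) and (3.4) in $\xi$, and use (3.1) for each fixed $z$. The weights that occur are $e^{(\beta+\operatorname{Im}z)\gamma n\cdot x}$ with $|\operatorname{Im}z|\le\beta\theta$, as required. ∎

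**Lemma 3.2.** For $0<\beta\le1$ there are $c_\beta,C_\beta>0$ such that, for $h\le c_\beta$, $\varepsilon\le c_\beta h$ and $u\in\mathcal D_\varepsilon$,
$$\|e^{-\beta d_\Omega/h}e(u)\|\le C_\beta\big(\|g\,dS\|_{-1,h}+h\|f\|+h\|\nabla u\|\big).$$

*Proof.* Put
$$\ell=h^{1/(1+\alpha)},\qquad\theta=\frac{\alpha}{2(1+\alpha)},\qquad Y_s=\|e^{-s\beta d_\Omega/h}e(u)\|,$$
so that $(h/\ell)^{1/\theta}=h^2$. Let $\{x_j\}$ be a maximal $\ell$-separated subset of $\partial\Omega$. The balls $B(x_j,2\ell)$ cover $\Omega_\ell$, and the balls $B^j=B(x_j,3\ell)$ have bounded overlap. Choose cutoffs $\psi_j\in C_c^\infty(B^j)$ equal to $1$ on $B(x_j,2\ell)$, with $|\nabla\psi_j|\le C/\ell$.

On $\overline\Omega\cap B^j$ we have
$$|d_\Omega(x)+n(x_j)\cdot(x-x_j)|\le C\ell^{1+\alpha}=Ch.$$
So $w_j=e^{\beta n(x_j)\cdot(x-x_j)/h}$ is comparable to $e^{-\beta d_\Omega/h}$ there, and in particular $w_j\le C_0$ there. By (2.5),
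$$P(\psi_ju)=\psi_jg\,dS+\psi_jf-\partial_i(A^\varepsilon_{ik}u\,\partial_k\psi_j)-\partial_i\psi_j\,A^\varepsilon_{ik}\partial_ku.$$
Lemma 3.1 gives numbers $s_j\in[1-\theta,1+\theta]$ such that
$$\|w_j\psi_ju\|_{1,h}\le C\Big(\|b_jg\,dS\|_{-1,h}+h\|f\|_{B^j}+\frac h\ell\|e^{-(1-\theta)\beta d_\Omega/h}e(u)\|_{B^j}\Big),$$
where $b_j=\psi_j\min(w_j,C_0)^{s_j}$.

We have $|b_j|+h|\nabla b_j|\le C$, so bounded overlap gives $\|\sum b_jv_j\|_{1,h}^2\le C\sum\|v_j\|_{1,h}^2$. By duality,
$$\sum_j\|b_jg\,dS\|^2_{-1,h}\le C\|g\,dS\|^2_{-1,h}.$$
Sum the squares of the local estimates and add the contribution of $\Omega\setminus\Omega_\ell$:
$$Y_1\le C\big(\|g\,dS\|_{-1,h}+h\|f\|+(h/\ell)Y_{1-\theta}+e^{-\beta\ell/h}Y_0\big).$$
Hölder's inequality gives $Y_{1-\theta}\le Y_1^{1-\theta}Y_0^\theta$. By Young's inequality the third term contributes at most $\frac12Y_1+Ch^2Y_0$. Finally, $e^{-\beta\ell/h}\le Ch^2$, and $Y_0\le Ch^{-1}\|\nabla u\|$ by Poincaré's inequality. ∎

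## 4. Lattice translations and their boundary terms

Let $u\in\mathcal D_\varepsilon$, $y\in\varepsilon\Lambda$ and $\varphi\in C_c^\infty(\mathbb R^d)$. Write $u^y=u(\cdot+y)$, and define
$$\mathcal B_y(\varphi)=\int_{\partial\Omega}\big[\varphi(x)\,u(x+y)\cdot\bar g(x)-\varphi(x-y)\,\bar u(x-y)\cdot g(x)\big]\,dS(x).$$
Test (2.5) with $(\varphi\bar u)(\cdot-y)$, test its conjugate with $\varphi u^y$, and subtract. Since $A^\varepsilon$ is symmetric and invariant under translation by $y$, we obtain
$$\mathcal B_y(\varphi)=\int\varphi\,(F^y\cdot\bar u-u^y\cdot\bar F)-\int\partial_i\varphi\,\big(A^\varepsilon_{ij}\partial_ju^y\cdot\bar u-A^\varepsilon_{ij}\partial_j\bar u\cdot u^y\big). \tag{4.1}$$
No derivative of $A^\varepsilon$ appears.

We now identify the limit of the left side. Let $I$ be a bounded open interval and $\Sigma=\bar I\times\partial\Omega$, with points $p=(t,x)$ and measure $dp=dt\,dS$. Consider a sequence of numbers $\varepsilon,h$ and functions $u\in C(\bar I;\mathcal D_\varepsilon)$, with the index suppressed, such that
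$$h\to0,\qquad\frac\varepsilon h\to0,\qquad\int_I\big(\|g\|^2_{\partial\Omega}+\|\nabla u\|^2\big)dt\le C,\qquad h\int_I\|f\|^2dt\to0. \tag{4.2}$$
Every $z\in\mathbb R^d$ is then a limit of points $y/h$ with $y\in\varepsilon\Lambda$.

**Proposition 4.1.** Along a subsequence, there are a finite measure $\mathfrak m\ge0$ on $\Sigma$ and a measurable family of continuous functions $G_p:\mathbb R^d\to\mathbb C^{m\times m}$ with the following properties. Here $n=n(x)$, and statements about $p$ hold $\mathfrak m$-almost everywhere.

**(a)** $G_p$ vanishes on $\{z\cdot n\ge0\}$. On $\{z\cdot n\le0\}$ it is smooth and solves $(\mathcal L_0-1)G_p=0$, and its derivatives are locally bounded uniformly in $p$. For every $\beta>0$, $|G_p(z)|\le C_{p,\beta}e^{\beta|z|}$.

**(b)** There is a finite measure $\nu_p$ on $n^\perp$, with nonnegative Hermitian matrix values, such that the one-sided derivative satisfies
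$$\mathbf a(n)\,\partial_nG_p(z)=\int e^{i\eta\cdot z}\,d\nu_p(\eta)\qquad(z\in n^\perp).$$

**(c)** Put $W_p(z)=\operatorname{tr}G_p(z)-\overline{\operatorname{tr}G_p(-z)}$. If $y/h\to z$ and $\varphi\in C_c^\infty(\mathbb R^{1+d})$, then
$$h^{-1}\int_I\mathcal B_y(\varphi)\,dt\to\int_\Sigma\varphi(p)W_p(z)\,d\mathfrak m.$$

**(d)** If $g\to0$ in $L^2(I\times\Gamma)$, then $G_p=0$ for $p\in\bar I\times\Gamma$.

**(e)** If $\nu_p=0$ almost everywhere, then $h^{-1}\int_I\|g\,dS\|^2_{-1,h}\,dt\to0$.

*Proof.* *Construction.* Put $U_p(z)=h^{-1}u(t,x+hz)$ and $B_R=B(0,R)$. By (2.1), (2.3) and Lemma 3.2,
$$\limsup\int_\Sigma\|U_p\|^2_{H^1(B_R)}\,dp\le C_\beta R^{d-1}e^{2\beta R}\qquad(0<\beta\le1,\ R\in\mathbb N). \tag{4.3}$$
Hence the $H^1(B_R)$-valued measures $U_p\,g(p)^*dp$ have bounded total variation. Along a diagonal subsequence they converge weak-* for every $R$, to limits $\mathbf G^R$.

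Let $\mathfrak m=\sum_Rc_R|\mathbf G^R|$, with $c_R>0$ small enough to make this finite. By the Radon–Nikodym theorem for Hilbert-valued measures, there are $G_p\in H^1_{\rm loc}(\mathbb R^d)$ with
$$\mathbf G^R=G_p|_{B_R}\,\mathfrak m,\qquad\|G_p\|_{H^1(B_R)}\le1/c_R.$$
Property (d) is immediate. Lower semicontinuity of the total variation and (4.3) give $\int\|G_p\|_{H^1(B_R)}d\mathfrak m\le C_\beta R^de^{\beta R}$. Thus, for almost every $p$,
$$\sum_Re^{-2\beta R}\|G_p\|_{H^1(B_R)}<\infty\qquad\text{for all }\beta>0. \tag{4.4}$$

*Proof of (a).* Let $K_p=(\mathcal L_0-1)G_p$ in $\mathcal D'(\mathbb R^d)$. For scalar $\psi\in C_c^\infty(B_R)$ and $x\in\mathbb R^d$, put
$$M_\psi(t,x)=h^{1-d}\int_{\partial\Omega}\psi\Big(\frac{x'-x}h\Big)g(t,x')\,dS(x').$$
Apply (2.7), componentwise, with $v=h^{1-d}\psi((\cdot-x)/h)$. It bounds $|\langle(\mathcal L_0-1)U_p,\psi\rangle-M_\psi(p)|$ by a constant times
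$$h^{1-d/2}\|f\|_{B(x,Rh)}+\frac\varepsilon h\Big(\|U_p\|_{H^1(B_R)}+h^{1-d}\int_{\partial\Omega\cap B(x,Rh)}|g|\,dS\Big).$$
This tends to zero in $L^2(\Sigma)$, by (2.1), (4.2), (4.3) and Schur's test. Therefore, for $\varphi\in C(\Sigma)$,
$$\int_\Sigma\varphi\,M_\psi\,g^*\,dp\to\int_\Sigma\varphi\,\langle K_p,\psi\rangle\,d\mathfrak m. \tag{4.5}$$

Fix $x_1\in\partial\Omega$. If $\operatorname{supp}\psi\subset\{z\cdot n(x_1)>0\}$, then $\langle U_p,\psi\rangle=0$ for $x$ near $x_1$ and $h$ small. If $\operatorname{supp}\psi$ misses $n(x_1)^\perp$, then likewise $M_\psi(p)=0$. Using a countable dense family of test functions, we conclude that $G_p=0$ on $\{z\cdot n>0\}$ and $\operatorname{supp}K_p\subset n^\perp$.

So $G_p$ solves a constant-coefficient elliptic system in a half-space, with zero Dirichlet data. Elliptic regularity and (4.4) give (a). Green's formula shows that $K_p$ is $\mathbf a(n)\partial_nG_p$ times surface measure on $n^\perp$.

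*Proof of (b).* Let $\psi^\sharp(z)=\int\psi(z+w)\bar\psi(w)\,dw$ and $\varphi\in C_c(\mathbb R^{1+d})$. Expanding the product and using the uniform continuity of $\varphi$ and (4.5), we get
$$h^{-1}\int_I\int_{\mathbb R^d}\varphi\,M_\psi M_\psi^*\,dx\,dt=\int_\Sigma\varphi\,M_{\psi^\sharp}\,g^*\,dp+o(1)\to\int_\Sigma\varphi\,\langle K_p,\psi^\sharp\rangle\,d\mathfrak m. \tag{4.6}$$
Hence, for almost every $p$, the matrix $\langle K_p,\psi^\sharp\rangle$ is nonnegative for all $\psi$. Taking $\psi$ to be a product of tangential and normal factors shows that $\mathbf a(n)\partial_nG_p$ is a positive definite function on $n^\perp$. Bochner's theorem gives (b).

*Proof of (c).* For fixed $z$, interpret $U_p(z)$ as the trace on $\partial\Omega$ of $h^{-1}u^{hz}$. Let $z,z'\in B_R$. Apply (2.2) to $u^{hz}-u^{hz'}$ with $r=h|z-z'|$, and then Lemma 3.2:
$$\int_\Sigma|U_p(z)-U_p(z')|^2dp\le C|z-z'|\,h^{-1}\int_I\|\nabla u\|^2_{\Omega_{3Rh}}dt\le C_R|z-z'|.$$
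Also $U_p(0)=0$. So the functions $z\mapsto\int\varphi\,U_p(z)g^*dp$ are locally bounded and equicontinuous. They converge to $\int\varphi\,G_p(z)\,d\mathfrak m$ as distributions, hence locally uniformly. Evaluate their matrix traces at $\pm y/h$, and use that $\varphi(t,x-y)\to\varphi(t,x)$ uniformly. This gives (c).

*Proof of (e).* Now $K_p=0$, so (4.6) gives $h^{-1}\int_I\|M_\psi\|^2dt\to0$. Take $\psi\ge0$ supported in $B_s$ with integral $1$. For $v\in H^1(\mathbb R^d)$ let $v_s=h^{-d}\psi(\cdot/h)*v$. Then
$$\int_{\partial\Omega}g\cdot v_s=h^{-1}\int M_\psi\cdot v,\qquad\|v-v_s\|_{\partial\Omega}\le C(sh)^{1/2}\|\nabla v\|,$$
the latter by (2.2). Therefore
$$h^{-1}\|g\,dS\|^2_{-1,h}\le2h^{-1}\|M_\psi\|^2+Cs\|g\|^2_{\partial\Omega}.$$
Integrate over $I$, pass to the limit, and let $s\to0$. ∎

## 5. The upper bounds

**Proof of Theorem 1.** If the theorem fails, there is a sequence with $\varepsilon\omega\to0$, $\|g\|_{\partial\Omega}=1$ and $\omega\|u\|+\|f\|\to0$, where $f=F-\omega^2\rho^\varepsilon u$. Lemma 2.1 gives
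$$1\le C(1+\omega)(\omega\|u\|+\|f\|),$$
so $\omega\to\infty$. Put $h=1/\omega$. Testing the equation with $\bar u$ shows that $\|\nabla u\|\to0$. Regarded as constant in time on $I=(0,1)$, the sequence satisfies (4.2).

Since $\rho^\varepsilon$ is invariant under $\varepsilon\Lambda$, we may replace $F$ by $f$ in (4.1). Hence
$$h^{-1}|\mathcal B_y(\varphi)|\le C_\varphi(\|f\|+\|\nabla u\|)\,\omega\|u\|\to0.$$
By Proposition 4.1(c), $W_p=0$ for almost every $p$. On $\{z\cdot n\le0\}$ we have $W_p=\operatorname{tr}G_p$. Thus
$$0=\operatorname{tr}\partial_nG_p(0)=\operatorname{tr}\big(\mathbf a(n)^{-1}\nu_p(n^\perp)\big).$$
As $\mathbf a(n)>0$ and $\nu_p\ge0$, this forces $\nu_p=0$.

Proposition 4.1(e) and Lemma 3.2 now give $h^{-1}\|e(u)\|^2_{\Omega_h}\to0$. By (2.6),
$$1=\|g\|^2_{\partial\Omega}\le C\big(h^{-1}\|e(u)\|^2_{\Omega_h}+h\|f\|^2\big)\to0,$$
a contradiction. ∎

**Lemma 5.1.** There is $\delta_1>0$ such that, for every $\delta_1$-filtered wave and every interval $J$,
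$$\int_J\|g\|^2_{\partial\Omega}\,dt\le C(1+|J|)E(u).$$

*Proof.* Choose a Schwartz function $\vartheta$ with $|\vartheta|\ge1$ on $[0,1]$ and with $\hat\vartheta(\tau)=\int\vartheta e^{i\tau t}dt$ supported in $[-1,1]$. The Fourier transform of $\vartheta g$ at $\tau$ is $\partial_\nu v_\tau$, where
$$v_\tau=\sum_jc_j\hat\vartheta(\tau-\omega_j)\frac{\Phi_j}{|\omega_j|}.$$
Since $|\omega_j|\ge c>0$, the nonzero terms have $|\tau|+|\omega_j^2-\tau^2|\le C|\omega_j|$. For small $\delta_1$, Theorem 1 therefore applies with $\omega=|\tau|$ and gives
$$\|\partial_\nu v_\tau\|^2_{\partial\Omega}\le C\sum_j|c_j\hat\vartheta(\tau-\omega_j)|^2.$$
Plancherel's theorem proves the claim for $J=[0,1]$. The general case follows by translation in time. ∎

## 6. Homogenisation of energy transport

A **packet at frequency $\omega\in\mathbb R$** is a wave (1.1) with $c_j=0$ unless $|\omega_j-\omega|\le|\omega|^{1/4}$.

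Consider a sequence of packets with $E(u)=1$, $\omega\to+\infty$ and $\varepsilon\omega\to0$. Put $h=1/\omega$. From (1.1), uniformly in $t$,
$$h^{-2}\int\rho^\varepsilon|u|^2\to1,\qquad\|\nabla u\|\le C,\qquad\|\partial_tu+iu/h\|\to0,\qquad\|f\|\le Ch^{-1/4}. \tag{6.1}$$
Together with Lemma 5.1, this gives (4.2) on any bounded interval $I$. So Proposition 4.1 applies.

The functions $w=u/h$ and $h\nabla w$ are bounded in $L^2(I\times\mathbb R^d)$. Along a subsequence, $w$ therefore has a semiclassical measure [10, 11]. This is a finite measure $\mu$ on $I\times\overline\Omega\times\mathbb R^d$, with nonnegative Hermitian matrix values, such that
$$\iint\varphi\,\big(b(-ih\nabla)w\big)w^*\,dx\,dt\to\int\varphi(t,x)b(\xi)\,d\mu \tag{6.2}$$
for $\varphi\in C_c^\infty(I\times\mathbb R^d)$ and $b\in C_c^\infty(\mathbb R^d)$. The bound on $h\nabla w$ extends (6.2) to smooth $b$ with $|b(\xi)|\le C(1+|\xi|)$, because the frequencies $|\xi|>R$ contribute $O(1/R)$.

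**Proposition 6.1.** The time marginal of $\operatorname{tr}\mu$ is $dt$, and $(\mathbf a(\xi)-1)\mu=0$. In particular $|\xi|\le1/c_*$ on $\operatorname{supp}\mu$. For $\varphi\in C_c^\infty(I\times\mathbb R^d)$ and $z\in\mathbb R^d$,
$$\int e^{iz\cdot\xi}\operatorname{tr}\big[(2\partial_t\varphi+\nabla_x\varphi\cdot\nabla_\xi\mathbf a(\xi))\,d\mu\big]=i\int_\Sigma\varphi\,W_p(z)\,d\mathfrak m. \tag{6.3}$$

*Proof.* Lemma 2.2 gives $\int(\rho^\varepsilon-1)|w|^2=O(\varepsilon/h)$. With (6.1) and (6.2), this proves the first claim.

Let $b\in C_c^\infty$ and $\varphi$ be real. In (2.7), take $v$ to be a coordinate vector times a component of $\overline{b(-ih\nabla)(\varphi u)}$. Then $\|[v]\|\le Ch$ and $\|v\|_{\partial\Omega}+h\|\nabla v\|_{\partial\Omega}\le Ch^{1/2}$. It follows that
$$\int_I\langle(\mathcal L_0-h^{-2})u,v\rangle\,dt\to0.$$
By (6.2), this says that $\int\varphi\,b\,(\mathbf a-1)\,d\mu=0$, which is the second claim.

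For (6.3), divide (4.1) by $h$, integrate in time, and let $y/h\to z$. The left side tends to $\int\varphi W_p(z)\,d\mathfrak m$. Since $F=-\rho^\varepsilon\partial_t^2u$, the first term on the right becomes
$$h^{-1}\iint\rho^\varepsilon\,\partial_t\varphi\,(\partial_tu^y\cdot\bar u-u^y\cdot\partial_t\bar u)\to-2i\int\partial_t\varphi\,e^{iz\cdot\xi}\,d\operatorname{tr}\mu,$$
by (6.1), Lemma 2.2 and (6.2).

In the second term, apply Lemma 2.2 to $\bar u$ with $\Psi_j=h^{-1}\partial_j\varphi\,u^y$, and to $u$ with $\Psi_j=h^{-1}(\partial_j\varphi\,\bar u)(\cdot-y)$. In both cases
$$\|\Psi\|+h\|\nabla\Psi\|+h^{1/2}\|\Psi\|_{\partial\Omega}\le C,\qquad\|F\|\le C/h.$$
So replacing $A^\varepsilon$ by $\hat A$ costs $O(\varepsilon/h)$. By (6.2) and an integration by parts, the second term, with its sign, tends to
$$-i\int e^{iz\cdot\xi}\,\partial_j\varphi\;\xi_k\operatorname{tr}\big[(\hat A_{jk}+\hat A_{kj})\,d\mu\big].$$
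Since $(\hat A_{jk}+\hat A_{kj})\xi_k=\partial_{\xi_j}\mathbf a(\xi)$, this proves (6.3). ∎

## 7. Observability of packets

We use Smirnov's decomposition theorem [22, Theorem C]. It states that a finite vector measure $\mathbf J$ on $\mathbb R^N$ whose divergence is a finite measure splits, without cancellation, into a divergence-free part and an integral of oriented rectifiable curves of finite length. In that integral neither the total variations nor the divergences cancel.

Consequently, if $\operatorname{div}\mathbf J\ne0$, there is a curve, parametrised by arc length, that runs from $\operatorname{supp}(\operatorname{div}\mathbf J)^+$ to $\operatorname{supp}(\operatorname{div}\mathbf J)^-$ and whose tangent equals $d\mathbf J/d|\mathbf J|$ almost everywhere. It can be chosen to spend zero length in a given $|\mathbf J|$-null set.

**Proposition 7.1.** Assume (M) or (G), and let $T_1>T_0$. There are $\omega_*,\delta_2,C_1>0$ such that every packet at a frequency $\omega$ with $\omega_*\le|\omega|\le\delta_2/\varepsilon$ satisfies
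$$E(u)\le C_1\int_J\|g\|^2_\Gamma\,dt$$
on every interval $J$ of length $T_1$.

*Proof.* By conjugation and time translation, it suffices to treat $\omega>0$ and $J=I=(0,T_1)$. If the claim fails, there is a sequence as in Section 6 with $g\to0$ in $L^2(I\times\Gamma)$. By Proposition 4.1(d), $G_p=0$ and $\nu_p=0$ for $x\in\Gamma$.

**Case (M).** By Proposition 4.1(a) and (b), uniformly in $p$,
$$W_p(z)=b_p\,z\cdot n+O(|z|^2),\qquad b_p=\operatorname{tr}\big(\mathbf a(n)^{-1}\nu_p(n^\perp)\big)\ge0.$$
Differentiate (6.3) in $z_j$ at $z=0$. Take $\varphi=\vartheta(t)(x-x_0)_j$ near $\overline\Omega$, with $0\le\vartheta\in C_c^\infty(I)$, and sum over $j$. Since $(\xi\cdot\nabla_\xi\mathbf a)\mu=2\mathbf a\mu=2\mu$, we get
$$2\int\vartheta'(t)\,(x-x_0)\cdot\xi\;d\operatorname{tr}\mu+2\int\vartheta\,dt=\int\vartheta\;(x-x_0)\cdot n\;b_p\,d\mathfrak m\le0.$$
Hence $2\int\vartheta\le T_0\int|\vartheta'|$. Letting $\vartheta$ increase to $1_I$ with $\int|\vartheta'|=2$ gives $T_1\le T_0$, a contradiction.

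**Case (G).** Here $m=1$. After a linear change of variables at the outset, which preserves all our hypotheses, we may assume that $\hat A$ is the identity.

*Step 1: the reflection law.* By Proposition 4.1(b), the two one-sided normal derivatives of $W_p$ on $n^\perp$ agree. So $(\Delta+1)W_p=0$ on all of $\mathbb R^d$. Then $e^sW_p(z)$ is harmonic on $\mathbb R^{d+1}$, and $W_p$ extends to an entire function. The Fourier transform of the positive measure $\nu_p$ is therefore entire, so $\nu_p$ has all exponential moments. It follows that
$$W_p(z)=\int_{n^\perp}e^{i\eta\cdot z}\,\frac{\sin(\kappa\,z\cdot n)}{\kappa}\,d\nu_p(\eta),\qquad\kappa=\sqrt{1-|\eta|^2}, \tag{7.1}$$
because both sides are analytic solutions with the same Cauchy data on $n^\perp$.

For $R>0$ this gives
$$W_p(Rn)\ge-R\,\nu_p(n^\perp)+\int_{|\eta|>1}\frac{\sinh(|\kappa|R)}{|\kappa|}\,d\nu_p.$$
The subexponential growth in Proposition 4.1(a) forces $\operatorname{supp}\nu_p\subset\{|\eta|\le1\}$.

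Let $\sigma$ be the image of $\frac14\,ds\,d\nu_p(\eta)\,d\mathfrak m(p)$, $s\in[-1,1]$, under the map $(s,\eta,p)\mapsto(p,\eta+s\kappa n)$. It is a finite nonnegative measure carried by $\{x\in\partial\Omega\setminus\Gamma,\ |\xi|\le1\}$. We have
$$\frac{\sin(\kappa\,z\cdot n)}\kappa=\frac{z\cdot n}2\int_{-1}^1e^{is\kappa z\cdot n}\,ds.$$
So (6.3) and (7.1) give
$$\int(\partial_tb+\xi\cdot\nabla_xb)\,d\mu=\int n(x)\cdot\nabla_\xi b\;d\sigma \tag{7.2}$$
for $b=\varphi(t,x)e^{iz\cdot\xi}$. Both measures have bounded support, so by density (7.2) holds for all $b\in C_c^\infty(I\times\mathbb R^{2d})$. In other words, the vector measure $(\mu,\xi\mu,-n\sigma)$ is divergence-free in $(t,x,\xi)\in I\times\mathbb R^{2d}$.

*Step 2: a ray that is not observed.* Choose $\tau>0$ with $T_1-2\tau>T_0$. Let $\vartheta\in C_c^\infty(I)$ be nondecreasing on $(0,\tau)$, equal to $1$ on $[\tau,T_1-\tau]$, and nonincreasing afterwards. The measure $\mathbf J=\vartheta\,(\mu,\xi\mu,-n\sigma)$ has divergence $\vartheta'\mu$. This is nonzero because $\mu$ has time marginal $dt$.

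Smirnov's theorem gives a Lipschitz curve $(t(s),x(s),\xi(s))$ from $\{t\le\tau\}$ to $\{t\ge T_1-\tau\}$, with $x(s)\in\overline\Omega$, such that almost everywhere
$$t'=q_1,\qquad x'=q_1\xi,\qquad\xi'=-q_2\,n(x),\qquad q_1,q_2\ge0.$$
Here $q_1>0$ only where $|\xi|=1$, and $q_2>0$ only where $x\in\partial\Omega\setminus\Gamma$.

Since $|x'|=t'$, we have $x(s)=X(t(s))$ for a Lipschitz curve $X$. The map $t(\cdot)$ sends $q_1\,ds$ to Lebesgue measure, and $\dot X(t(s))=\xi(s)$ for $q_1\,ds$-almost every $s$. So $|\dot X|=1$ almost everywhere. For $\psi\in C_c^\infty(\tau,T_1-\tau)$,
$$\int\dot\psi\,\dot X\,dt=\int(\psi\circ t)'\,\xi\,ds=\int\psi(t(s))\,n(x(s))\,q_2\,ds.$$
Thus $\ddot X=-n(X)\lambda_X$, where $\lambda_X$ is the image of $q_2\,ds$ under $t(\cdot)$. This measure gives no mass to $\{X\in\Gamma\}$. Restricting $X$ to an interval of length $T_0$ contradicts (G). ∎

## 8. Proofs of Theorem 2 and Corollary 3

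The upper bound is Lemma 5.1. By time translation, it suffices to prove the lower bound for $T=T_*$. Fix $T_0<T_1<T_2<T_*$ and a closed interval $J\subset(0,T_2)$ of length $T_1$. Let $\delta\le\min(\delta_1,\delta_2/2)$.

*Step 1: summing packets.* Take a real $\chi\in C_c^\infty(-1,1)$ with $\int\chi^2=1$, and write $\chi(r)=\int k(s)e^{irs}ds$. For $L\ge2$ and $\tau\in\mathbb R$, let $u_\tau$ be the wave with coefficients $\chi((\omega_j-\tau)/L)\,c_j$. Its traction is
$$g_\tau(t)=\int Lk(Ls)e^{-i\tau s}g(t-s)\,ds.$$
Plancherel's theorem in $\tau$ gives
$$\frac1L\int_{\mathbb R}\int_J\|g_\tau\|_\Gamma^2\,dt\,d\tau=\int2\pi L|k(Ls)|^2\int_{J-s}\|g\|_\Gamma^2\,dt\,ds.$$
The weight $2\pi L|k(Ls)|^2$ is a probability density that concentrates at $0$ as $L\to\infty$. By Lemma 5.1, we can therefore fix $L$ so large that the right side is at most
$$\int_0^{T_2}\|g\|_\Gamma^2\,dt+\frac{E(u)}{2C_1}.$$

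If $|\tau|\ge\tau_*:=\max(\omega_*,L^4)$, then $u_\tau$ is a packet at frequency $\tau$, and it vanishes unless $|\tau|\le2\delta/\varepsilon$. Apply Proposition 7.1 and integrate over these $\tau$ against $d\tau/L$. With $N=\tau_*+L$, the result is
$$\frac12E(u)\le C_1\int_0^{T_2}\|g\|_\Gamma^2\,dt+\sum_{|\omega_j|\le N}|c_j|^2. \tag{8.1}$$

*Step 2: removing the last term.* Suppose the theorem fails. Then there is a sequence of $\delta$-filtered waves with $\delta\to0$, $E(u)=1$, and $g\to0$ in $L^2((0,T_*)\times\Gamma)$. Since $\omega_1\ge c>0$, we have $\varepsilon\to0$.

By the min–max principle, $\omega_j$ is comparable, uniformly in $\varepsilon$, to the $j$-th Dirichlet frequency of the vector Laplacian. So we may assume that $\omega_j\to\omega_j^0$ for each $j$, and $\omega_j^0\to\infty$ as $j\to\infty$. Choose $K$ with $N<\omega_K^0<\omega_{K+1}^0$, and let $a=(T_*-T_2)/(2K)$.

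Following Haraux [12], apply to $u$ in succession the $2K$ operators
$$u\mapsto u-\frac1a\int_0^ae^{i\omega_js}u(\cdot+s)\,ds,\qquad0<|j|\le K.$$
This removes the modes with $|j|\le K$. Because of the spectral gap, it multiplies the other coefficients by factors whose moduli are bounded below, uniformly along the tail of the sequence. The traction of the new wave tends to zero in $L^2((0,T_2)\times\Gamma)$. So (8.1) gives $\sum_{|j|>K}|c_j|^2\to0$. By Lemma 5.1, the traction of that part of $u$ also tends to zero.

Pass to a subsequence so that, for $|j|\le K$,
$$c_j\to c_j^0,\qquad\Phi_j\rightharpoonup\Phi_j^0\ \text{ in }H_0^1(\Omega),\qquad\partial_\nu\Phi_j\rightharpoonup g_j^0\ \text{ in }L^2(\partial\Omega).$$
By Lemma 2.2 and compactness, $\Phi_1^0,\dots,\Phi_K^0$ are orthonormal in $L^2(\Omega)$, and
$$(\mathcal L_0-(\omega_j^0)^2)\Phi_j^0=g_j^0\,dS\quad\text{in }\mathbb R^d.$$
Moreover $\sum|c_j^0|^2=1$, and $\sum c_j^0e^{-i\omega_j^0t}g_j^0/|\omega_j^0|=0$ on $(0,T_*)\times\Gamma$.

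Distinct exponentials are linearly independent. So for some $\omega$, the function $w=\sum_{\omega_j^0=\omega}c_j^0\Phi_j^0$ is nonzero and has zero traction on $\Gamma$. Let $B$ be a ball centred on $\Gamma$ with $B\cap\partial\Omega\subset\Gamma$. Then $(\mathcal L_0-\omega^2)w=0$ in the connected open set $\Omega\cup B$, so $w$ is analytic there. It vanishes on $B\setminus\overline\Omega$, hence everywhere. This contradiction proves Theorem 2. ∎

**Proof of Corollary 3.** For part 1, apply Theorem 2 to $e^{-i\omega_jt}\Phi_j$.

Part 2 is Lions's duality argument. The modes $y^j=\int\rho^\varepsilon y\cdot\Phi_j$ of the controlled solution satisfy
$$\ddot y^j+\omega_j^2y^j=-\int_\Gamma v\cdot\partial_\nu\Phi_j.$$
Those with $\omega_j\le\delta/\varepsilon$ are at rest at time $T$ exactly when
$$\int_0^T\!\!\int_\Gamma v\cdot\partial_\nu u=\langle y_1,u(0)\rangle-\int\rho^\varepsilon y_0\cdot\partial_tu(0)$$
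for all $\delta$-filtered $u$. By Theorem 2, the right side is a linear functional of $\partial_\nu u\in L^2((0,T)\times\Gamma)$, of norm at most $CT^{-1/2}(\|y_0\|_{L^2}+\|y_1\|_{H^{-1}})$. The Riesz representation theorem gives $v$. ∎

## 9. Proof of Theorem 4

We construct a wave with zero group velocity at a band edge. Take $m=1$, $\rho=1$ and $A_{ij}=a(y_1)\delta_{ij}$, where $a(y)=1+s\cos2\pi y$. Consider $H=-\partial_ya\,\partial_y$ on functions with $\psi(y+1)=-\psi(y)$.

At $s=0$ the eigenvalue $\pi^2$ is double. The perturbing form $\int_0^1\cos(2\pi y)|\psi'|^2$ has opposite signs on $\cos\pi y$ and $\sin\pi y$. So for a small fixed $s\ne0$, $H$ has a simple eigenvalue $k_0^2$, with $k_0>0$ and a real eigenfunction $\psi$.

Since $(a\psi'+(a\psi)')\psi=(a\psi^2)'$ has mean zero, we can solve
$$(H-k_0^2)\psi_1=a\psi'+(a\psi)'.$$
Fix $0\ne\varphi\in C_c^\infty(\Omega)$, and put
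$$\omega=k_0/\varepsilon,\qquad v=\varphi(x)\psi(x_1/\varepsilon)+\varepsilon\,\partial_1\varphi(x)\,\psi_1(x_1/\varepsilon).$$
The terms of order $\varepsilon^{-2}$ and $\varepsilon^{-1}$ in $(\mathcal L_\varepsilon-\omega^2)v$ cancel. Writing $v=\sum_{j\ge1}v_j\Phi_j$, we get, for small $\varepsilon$,
$$\sum|v_j|^2\asymp1,\qquad\sum(\omega_j^2-\omega^2)^2|v_j|^2\le C. \tag{9.1}$$

The wave
$$u=\omega^{-1}\sum_{0<\omega_j\le2\omega}v_je^{-i\omega_jt}\Phi_j$$
is $2k_0$-filtered, and $E(u)\asymp1$ by (9.1). Let $w=u-\omega^{-1}e^{-i\omega t}v$. We have
$$\omega_j|e^{-i\omega_jt}-e^{-i\omega t}|\le|t|\,|\omega_j^2-\omega^2|,$$
and $\omega_j^2\le\frac43(\omega_j^2-\omega^2)$ when $\omega_j>2\omega$. So (9.1) gives $\|\nabla w\|_\Omega\le C_T\varepsilon$ and $\|\mathcal L_\varepsilon w\|_\Omega\le C_T$ for $0\le t\le T$.

Since $v$ has compact support in $\Omega$, $\partial_\nu u=\partial_\nu w$. Estimate (2.6) with $h=\varepsilon$ now gives $\|\partial_\nu u\|^2_{\partial\Omega}\le C_T\varepsilon$. Normalising the energy proves the theorem with $M=2k_0$. ∎

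## References

1. M. Avellaneda, C. Bardos, J. Rauch, Contrôlabilité exacte, homogénéisation et localisation d'ondes dans un milieu non-homogène, *Asymptotic Anal.* 5 (1992).
2. M. Avellaneda, F. Lin, Compactness methods in the theory of homogenization, *Comm. Pure Appl. Math.* 40 (1987).
3. C. Bardos, G. Lebeau, J. Rauch, Sharp sufficient conditions for the observation, control, and stabilization of waves from the boundary, *SIAM J. Control Optim.* 30 (1992).
4. N. Burq, B. Dehman, J. Le Rousseau, Measure and continuous vector field at a boundary I: propagation equations and wave observability, preprint (2024).
5. C. Castro, Boundary controllability of the one-dimensional wave equation with rapidly oscillating density, *Asymptotic Anal.* 20 (1999).
6. C. Castro, E. Zuazua, Low frequency asymptotic analysis of a string with rapidly oscillating density, *SIAM J. Appl. Math.* 60 (2000).
7. K. Cherednichenko, M. Waurick, Resolvent estimates in homogenisation of periodic problems of fractional elasticity, arXiv:1706.02988.
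8. M. Dorodnyi, T. Suslina, Homogenization of hyperbolic equations with periodic coefficients in $\mathbb R^d$: sharpness of the results, arXiv:2007.13177.
9. J. Geng, S. Wang, W. Wang, Uniform boundary observability for periodic waves, I: up to the $\varepsilon^{-1}$ eigenvalue scale, arXiv:2610.33547.
10. P. Gérard, É. Leichtnam, Ergodic properties of eigenfunctions for the Dirichlet problem, *Duke Math. J.* 71 (1993).
11. P. Gérard, P. Markowich, N. Mauser, F. Poupaud, Homogenization limits and Wigner transforms, *Comm. Pure Appl. Math.* 50 (1997).
12. A. Haraux, Séries lacunaires et contrôle semi-interne des vibrations d'une plaque rectangulaire, *J. Math. Pures Appl.* 68 (1989).
13. L. Hörmander, *The Analysis of Linear Partial Differential Operators I*, Springer, 1983.
14. Z. Huang, J. Zhuge, Uniform boundary observability for periodic wave equations with low frequency exponent $4/3$, arXiv:2611.04661.
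15. C. Kenig, F. Lin, Z. Shen, Estimates of eigenvalues and eigenfunctions in periodic homogenization, *J. Eur. Math. Soc.* 15 (2013); arXiv:1209.5458.
16. C. Kenig, Z. Shen, Layer potential methods for elliptic homogenization problems, *Comm. Pure Appl. Math.* 64 (2011).
17. G. Lebeau, The wave equation with oscillating density: observability at low frequency, *ESAIM Control Optim. Calc. Var.* 5 (2000).
18. F. Lin, Z. Shen, Uniform boundary controllability and homogenization of wave equations, *J. Eur. Math. Soc.* 24 (2022), and erratum; arXiv:1904.12172.
19. J.-L. Lions, Exact controllability, stabilization and perturbations for distributed systems, *SIAM Rev.* 30 (1988).
20. M. Schatzman, A class of nonlinear differential equations of second order in time, *Nonlinear Anal.* 2 (1978).
21. Z. Shen, *Periodic Homogenization of Elliptic Systems*, Birkhäuser, 2018.
22. S. K. Smirnov, Decomposition of solenoidal vector charges into elementary solenoids, and the structure of normal one-dimensional currents, *St. Petersburg Math. J.* 5 (1994).
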